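\documentclass[letterpaper]{amsart}

\usepackage[letterpaper,left=1.5in,right=1.5in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks]{hyperref}
\usepackage[abbrev,lite]{amsrefs}

\title{Twisted varieties and the finiteness of $R$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\red}{red}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lau}[1]{(\!(#1)\!)}
\newcommand{\iso}{\cong}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{scholium}[theorem]{Scholium}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

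\begin{document}

\begin{abstract}
    We use Gauss valuations and twisting by non-cyclic abelian groups to construct smooth
    projective rationally connected varieties over $\CC\Lau{s}\Lau{t}$ whose rational points fall
    into uncountably many $R$-equivalence classes. This answers the finiteness question for
    $R$-equivalence over that field, and over $\CC\Lau{s,t}$, in the negative. Among the examples
    are a unirational, geometrically rational threefold and diagonal Fano hypersurfaces of every
    degree at least $4$. In each example, uncountably many of the $R$-equivalence classes have
    the same image in the Chow group of zero-cycles.
\end{abstract}

\maketitle

Let $X$ be a projective variety over a field $K$. Two points of $X(K)$ are directly
$R$-equivalent if they are the images of $0$ and $\infty$ under a $K$-morphism
$\PP^1\rightarrow X$. The equivalence relation that this generates is Manin's
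$R$-equivalence~\cite{manin}, and the set of classes is written $X(K)/R$. Since $R$-equivalent
points are rationally equivalent, there is a map
\begin{equation}\label{eq:chow}
    X(K)/R\rightarrow\CH_0(X).
\end{equation}
We call $X$ rationally connected if it is so over an algebraic closure of $K$. When $X$ is
smooth and rationally connected, the group $A_0(X)\subseteq\CH_0(X)$ of classes of degree $0$ is
killed by a positive integer~\cite{ct-cime}*{Proposition~11.1}. A basic problem in the arithmetic
of these varieties is to decide over which fields the set $X(K)/R$ must be finite.

Koll\'ar~\cite{kollar-local} proved that it is finite when $K$ is a local field of characteristic
$0$. The geometric counterparts of the local and global fields, which like the $p$-adic fields
have cohomological dimension $2$, are
\begin{equation}\label{eq:fields}
    \CC(s,t)\subset\CC\Lau{s,t}\subset\CC\Lau{s}\Lau{t}
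\end{equation}
and their finite extensions. The last of these is the closest to a $p$-adic field: it is complete,
it has only finitely many extensions of each degree, and its residue field has the same absolute
Galois group as a finite field. Colliot-Th\'el\`ene, Gille and Parimala~\cite{cgp} proved that a
connected linear algebraic group over any of these fields has only finitely many $R$-equivalence
classes, with a restriction on factors of type $E_8$ in the function field case. The question of
whether finiteness holds for all smooth projective rationally connected varieties over such
fields goes back to Colliot-Th\'el\`ene; we refer to~\cite{ct-cime}*{Section~10} for this
circle of problems and for the known cases.

The closest earlier result in the negative direction is also due to
Koll\'ar~\cite{kollar-specialization}, who found smooth quartic hypersurfaces over $\QQ(t)$ with
infinitely many $R$-equivalence classes. They degenerate to quartics
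$q_1^2+\cdots+q_m^2=0$, whose rational points all lie on the common zero locus of the quadrics
$q_i$. To make that locus a curve in a Fano hypersurface, one needs an anisotropic quadratic form
in at least three variables over the residue field, and there is no such form over $\CC\Lau{s}$ or
$\CC(s)$. More recently, a geometrically rational surface over $\QQ(s,t)$ for
which~\eqref{eq:chow} has an infinite fiber was constructed in~\cite{torsors}.

In this paper, we show that finiteness fails over $\CC\Lau{s}\Lau{t}$. The examples and their
points are defined over $\CC(s,t)$, so that it fails over all three of the
fields~\eqref{eq:fields} at once. In Theorem~\ref{thm:main}, we prove that a smooth projective
model of the geometrically rational threefold
\[
    y_1^2-sz_1^2=x^3-x=y_2^2-tz_2^2
\]
has uncountably many $R$-equivalence classes. In Theorem~\ref{thm:fano}, we prove the same for
certain Fano hypersurfaces of each degree $d\geq 4$, the simplest being the quartic threefold
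\[
    x_0^4+x_1^4+x_2^4+sx_3^4+tx_4^4=0.
\]
In both cases the inequivalent points which we exhibit lie in a single fiber
of~\eqref{eq:chow}. They cannot, therefore, be told apart by the Brauer group, by unramified
cohomology, or by any other invariant of zero-cycles.

The proofs refine the familiar fact that $R$-equivalence specializes, for which
see~\cite{kollar-specialization} and~\cite{madore}. A rational curve joining two rational points
degenerates to a chain of rational curves. The main observation is that each link of the chain
corresponds to a valuation whose value group is a \emph{cyclic} extension of that of $K$, so that
no link can absorb the ramification in both $s$ and $t$. When $X$ is the twist of a complex
$G$-variety by a totally ramified extension with abelian group $G$, this leads in
Theorem~\ref{thm:equivariant} to an exact description of $R$-equivalence among the fixed points of
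$G$, in terms of equivariant rational curves. The passage between fixed points of abelian groups
and rational points on twists is borrowed from the theory of essential dimension;
see~\cite{reichstein-youssin} and~\cite{duncan-reichstein}.

Our results do not touch the finiteness question over number fields or over $\CC(t)$ and
$\CC\Lau{t}$, nor the case of surfaces over the fields~\eqref{eq:fields}.

\section{Definitions}

Valuations are written additively and may have any rank. Let $L$ be a field with a valuation $v$,
having value group $\Gamma$ and residue field $k$. For a vector $a\in L^{n+1}$, we let $v(a)$ be
the least valuation of a coordinate of $a$. Every point of $\PP^n(L)$ is represented by a vector
with $v(a)=0$, and taking residues defines the reduction map
\[
    \red:\PP^n(L)\rightarrow\PP^n(k).
\]
If $v$ is trivial on a subfield $k_0\subseteq L$ and $Y$ is a projective $k_0$-variety, we obtain
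a map $\red:Y(L)\rightarrow Y(k)$. It is the map given by the valuative criterion of properness.
Hence it does not depend on the projective embedding, it commutes with $k_0$-morphisms of
projective varieties, and it is compatible with the $k_0$-automorphisms of $L$ that preserve $v$.

If $k$ is a field, then $k\Lau{s}\Lau{t}$ has a standard valuation, with value group $\ZZ^2$
ordered lexicographically and with residue field $k$. It records the order of a series in $t$,
followed by the order in $s$ of its leading coefficient.

Let $\tau$ be an indeterminate. For $\gamma\in\Gamma\otimes\QQ$, the Gauss valuation $w_\gamma$
on $L(\tau)$ is determined by
\[
    w_\gamma\Big(\sum_j c_j\tau^j\Big)=\min_j\big(v(c_j)+j\gamma\big).
\]
Its value group is $\Gamma_\gamma=\Gamma+\ZZ\gamma$, so there is an exact sequence
\begin{equation}\label{eq:cyclic}
    0\rightarrow\Gamma\rightarrow\Gamma_\gamma\rightarrow\ZZ/e\rightarrow 0,
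\end{equation}
where $e$ is the least positive integer such that $e\gamma\in\Gamma$. Choose $\varpi\in L$ with
$v(\varpi)=e\gamma$, and let $\sigma$ be the residue of $\tau^e/\varpi$. It is immediate from the
formula that $\sigma$ is transcendental over $k$. The exponents $j$ at which the minimum is
attained are congruent to one another modulo $e$, and it follows that the residue field of
$w_\gamma$ is $k(\sigma)$.

We identify a morphism $\phi:\PP^1_L\rightarrow\PP^n_L$ with a point of $\PP^n(L(\tau))$. Its
reduction at $w_\gamma$ is a point of $\PP^n(k(\sigma))$, that is, a morphism
\[
    \phi_\gamma:\PP^1_k\rightarrow\PP^n_k.
\]
The next proposition says that the specialization of an $R$-equivalence can be made out of these
morphisms alone.

\begin{proposition}\label{prop:chain}
    For every morphism $\phi:\PP^1_L\rightarrow\PP^n_L$, there are
    $\gamma_1,\ldots,\gamma_m\in\Gamma\otimes\QQ$ such that
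    \[
        \phi_{\gamma_1}(0)=\red\phi(0),\qquad\phi_{\gamma_m}(\infty)=\red\phi(\infty),
    \]
    and $\phi_{\gamma_r}(\infty)=\phi_{\gamma_{r+1}}(0)$ for $1\leq r<m$.
    \begin{proof}
        Write $\phi=[a_0+a_1\tau+\cdots+a_d\tau^d]$, with $a_j\in L^{n+1}$ and with $a_0$ and
        $a_d$ non-zero. Then $\phi(0)=[a_0]$ and $\phi(\infty)=[a_d]$. If $d=0$, take $m=1$ and
        $\gamma_1=0$. Assume that $d>0$. Throughout, we consider only those $j$ with
        $a_j\neq 0$.

        For $\gamma\in\Gamma\otimes\QQ$, let $J(\gamma)$ be the set of $j$ at which
        $v(a_j)+j\gamma$ is least, and let $i$ and $i'$ be the smallest and largest elements of
        $J(\gamma)$. Choose $c\in L$ with $v(c)=v(a_i)$. For $j\in J(\gamma)$, the integer $j-i$
        is divisible by $e$, and the vector $b_j=c^{-1}\varpi^{(j-i)/e}a_j$ has valuation $0$.
        Dividing the vector defining $\phi$ by $c\tau^i$ and reducing, we find that
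        \[
            \phi_\gamma=\Big[\sum_{j\in J(\gamma)}\overline{b}_j\,\sigma^{(j-i)/e}\Big],
        \]
        where $\overline{b}_j\neq 0$ is the residue of $b_j$. Therefore
        \begin{equation}\label{eq:ends}
            \phi_\gamma(0)=\red[a_i]\qquad\text{and}\qquad\phi_\gamma(\infty)=\red[a_{i'}].
        \end{equation}

        We now follow the edges of the Newton polygon. Put $j_0=0$. Given $j_{r-1}<d$, let
        \[
            \gamma_r=\max_{j>j_{r-1}}\frac{v(a_{j_{r-1}})-v(a_j)}{j-j_{r-1}},
        \]
        and let $j_r$ be the largest $j$ at which the maximum is attained. The process stops with
        $j_m=d$. We claim that $J(\gamma_r)$ has smallest element $j_{r-1}$ and largest element
        $j_r$. By construction,
        \begin{equation}\label{eq:edge}
            v(a_j)+j\gamma_r\geq v(a_{j_{r-1}})+j_{r-1}\gamma_r
        \end{equation}
        for $j\geq j_{r-1}$, with equality at $j_r$ and strict inequality for $j>j_r$. It remains
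        to see that~\eqref{eq:edge} holds strictly for $j<j_{r-1}$, which is vacuous if $r=1$. If
        $r>1$, then by induction $j_{r-1}$ is the largest element of $J(\gamma_{r-1})$. This
        implies that $\gamma_r<\gamma_{r-1}$, and that~\eqref{eq:edge} holds for all $j$ when
        $\gamma_r$ is replaced by $\gamma_{r-1}$. Since
        $(j-j_{r-1})(\gamma_r-\gamma_{r-1})>0$ for $j<j_{r-1}$, the claim follows. Together
        with~\eqref{eq:ends}, it proves the proposition.
    \end{proof}
\end{proposition}

When a group acts, there is a second equivalence relation to consider. Let $G$ be a finite abelian
group acting on a projective variety $Y$ over a field $k$. For a character
$\chi:G\rightarrow k^*$, let $\PP^1_\chi$ be the projective line on which $g$ acts as
multiplication by $\chi(g)$. We define \emph{equivariant $R$-equivalence} on $Y^G(k)$ to be the
equivalence relation generated by
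\[
    \psi(0)\sim\psi(\infty),
\]
where $\chi$ runs over all characters and $\psi:\PP^1_\chi\rightarrow Y$ over all $G$-equivariant
morphisms. The set of classes is written $Y^G(k)/R_G$. In the next section, we compare it with
ordinary $R$-equivalence on a twist of $Y$.

\section{Equivariant $R$-equivalence}

Let $G$ and $Y$ be as above, let $K$ be a field containing $k$, and let $L/K$ be a Galois
extension with group $G$. For a $K$-algebra $F$, the group $G$ acts on $Y(F\otimes_KL)$ in two
commuting ways. We write $g\cdot P$ for the action through $Y$, and ${}^gP$ for the action through
$L$. The twist of $Y$ by $L/K$ is the projective $K$-variety $X$, obtained by Galois descent, for
which
\[
    X(F)=\{P\in Y(F\otimes_KL)\mid\text{${}^gP=g\cdot P$ for all $g\in G$}\}.
\]
Thus $X_L\iso Y_L$, and $Y^G(k)$ is a subset of $X(K)$. Twisting is functorial for equivariant
morphisms.

We say that $L/K$ is \emph{totally ramified over $k$} if $L$ has a $G$-invariant valuation which is
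trivial on $k$ and has residue field $k$.

\begin{theorem}\label{thm:equivariant}
    If $L/K$ is totally ramified over $k$, then inclusion and reduction induce maps
    \[
        Y^G(k)/R_G\rightarrow X(K)/R\rightarrow Y^G(k)/R_G
    \]
    whose composite is the identity. In particular, two points of $Y^G(k)$ are $R$-equivalent on
    $X$ if and only if they are equivariantly $R$-equivalent on $Y$.
    \begin{proof}
        The twist of $\PP^1_\chi$ is a form of the projective line on which $0$ and $\infty$ are
        $K$-points, so it is isomorphic to $\PP^1_K$. Twisting an equivariant morphism
        $\psi:\PP^1_\chi\rightarrow Y$ therefore shows that $\psi(0)$ and $\psi(\infty)$ are
        $R$-equivalent on $X$. This gives the first map.

        Since $k\subseteq K$, the group $G$ acts trivially on the residue field of $L$. For
        $P\in X(K)\subseteq Y(L)$, we have
        \[
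            g\cdot\red P=\red(g\cdot P)=\red({}^gP)=\red P.
        \]
        So reduction maps $X(K)$ to $Y^G(k)$, and it is the identity on $Y^G(k)$. We must show
        that, for every $K$-morphism $\phi:\PP^1\rightarrow X$, the points $\red\phi(0)$ and
        $\red\phi(\infty)$ are equivariantly $R$-equivalent.

        Regard $\phi$ as a point of $Y(L(\tau))$ satisfying ${}^g\phi=g\cdot\phi$, where the Galois
        action fixes $\tau$. Each Gauss valuation $w_\gamma$ on $L(\tau)$ is $G$-invariant and
        trivial on $k$. The induced action on its residue field $k(\sigma)$ is given by
        \[
            g(\sigma)=\chi(g)\sigma,
        \]
        where $\chi(g)\in k^*$ is the residue of $\varpi/g(\varpi)$. As $G$ acts trivially on
        $k$, the function $\chi$ is a character. Reducing the identity ${}^g\phi=g\cdot\phi$ at
        $w_\gamma$ gives
        \[
            \phi_\gamma(\chi(g)\sigma)=g\cdot\phi_\gamma(\sigma)
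        \]
        in $Y(k(\sigma))$. In other words, $\phi_\gamma$ is an equivariant morphism
        $\PP^1_\chi\rightarrow Y$. After embedding $Y$ in a projective space,
        Proposition~\ref{prop:chain} provides a chain of such morphisms leading from
        $\red\phi(0)$ to $\red\phi(\infty)$.
    \end{proof}
\end{theorem}

An equivariant morphism $\PP^1_\chi\rightarrow Y$ takes its values in the fixed locus
$Y^{\ker\chi}$. If $G$ is not cyclic, then $\ker\chi$ is never trivial, and these fixed loci can
have very few rational curves even when $Y$ has many.

\begin{corollary}\label{cor:countable}
    In the situation of the theorem, let $k=\CC$, and let $C\subseteq Y^G$ be an irreducible
    curve which is not rational. Suppose that, for every character $\chi$ of $G$, the connected
    component of $Y^{\ker\chi}$ containing $C$ has only countably many rational curves. Then there
    is a countable subset $\Sigma\subset C(\CC)$ such that no two distinct points of
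    $C(\CC)\setminus\Sigma$ are $R$-equivalent on $X$.
    \begin{proof}
        Let $\Sigma$ be the set of points of $C$ which lie on a rational curve contained in some
        $Y^{\ker\chi}$. There are finitely many characters, and a rational curve meets $C$ in a
        finite set, so $\Sigma$ is countable. An equivariant morphism $\PP^1_\chi\rightarrow Y$
        whose image contains a point of $C(\CC)\setminus\Sigma$ is constant. Such a point is
        therefore equivariantly $R$-equivalent only to itself, and Theorem~\ref{thm:equivariant}
        applies.
    \end{proof}
\end{corollary}

\begin{remark}
    When $G$ is cyclic and $Y$ is a smooth rationally connected complex variety, Tian and
    Zong~\cite{tian-zong} have shown that any two fixed points are joined by an equivariant
    rational curve. This is why two variables are needed in all of our examples.
\end{remark}

\section{Theorems}

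We begin with the geometrically rational example, which can be treated directly and over a
general valued field. Let $K$ be a field of characteristic not $2$, and let $f\in K[x]$ be a monic
separable cubic. For $a\in K^*$, let $S_a\rightarrow\PP^1$ be the Ch\^atelet surface
\[
    y^2-az^2=F(x_0,x_1)u^2,\qquad F(x_0,x_1)=x_0^4f(x_1/x_0),
\]
a smooth projective conic bundle. Its projection to $\PP^1$ is smooth except at the point $y=z=0$
of the fiber over each of the four zeros of $F$.

Let $s,t\in K^*$. Because $F$ has simple zeros, the fiber product $S_s\times_{\PP^1}S_t$ is smooth
away from four geometric points, and at each of these it has the ordinary double point
$y_1^2-sz_1^2=y_2^2-tz_2^2$. Blowing them up, we obtain a smooth projective threefold
$X=X(f,s,t)$ with a morphism $\pi:X\rightarrow\PP^1$. It is a model of
\[
    y_1^2-sz_1^2=f(x)=y_2^2-tz_2^2,
\]
and it becomes rational over $K(\sqrt{s},\sqrt{t})$. If $E$ is the projective elliptic curve
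$y^2=f(x)$, then setting $y_1=y_2=y$ and $z_1=z_2=0$ defines a morphism
\[
    \iota:E\rightarrow X
\]
such that $\pi\circ\iota$ is the double cover $x:E\rightarrow\PP^1$.

\begin{proposition}\label{prop:invariant}
    Let $v$ be a valuation on $K$ with value group $\Gamma$ and with residue field $k$ of
    characteristic not $2$. Suppose that $v(s)$ and $v(t)$ are linearly independent in
    $\Gamma/2\Gamma$, and that $f$ has integral coefficients and separable reduction
    $\overline{f}$. Then the map
    \[
        \red\circ\,\pi:X(K)\rightarrow\PP^1(k)
    \]
    is constant on $R$-equivalence classes.
    \begin{proof}
        Let $\phi:\PP^1\rightarrow X$ be a $K$-morphism, put $x=\pi\circ\phi$, and suppose that
        $\red x(0)\neq\red x(\infty)$. Then $x$ is a non-constant element of $K(\tau)$. Applying
        Proposition~\ref{prop:chain} to $x:\PP^1_K\rightarrow\PP^1_K$, we find $\gamma$ such that
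        $x_\gamma$ is non-constant. This means that $w_\gamma(x)=0$ and that the residue
        $\overline{x}\in k(\sigma)$ is transcendental over $k$. Consequently
        $w_\gamma(f(x))=0$, and $f(x)$ has residue $\overline{f}(\overline{x})$.

        By~\eqref{eq:cyclic}, the kernel of
        $\Gamma/2\Gamma\rightarrow\Gamma_\gamma/2\Gamma_\gamma$ is isomorphic to the $2$-torsion
        of $\ZZ/e$, so it has order at most $2$. It cannot contain the classes of both $v(s)$ and
        $v(t)$. By symmetry, we may assume that $v(s)\notin 2\Gamma_\gamma$.

        The morphism $\phi$ gives a $K(\tau)$-point of the conic $y^2-sz^2=f(x)u^2$. At this point
        $u\neq 0$, because $s$ is not a square in $K(\tau)$. Thus
        \[
            f(x)=y^2-sz^2
        \]
        for some $y,z\in K(\tau)$. The value $w_\gamma(y^2)$ lies in $2\Gamma_\gamma$ if
        $y\neq 0$, whereas $w_\gamma(sz^2)$ does not if $z\neq 0$. So the two values are
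        different, and the smaller of them is $w_\gamma(f(x))=0$. It follows that $w_\gamma(y)=0$
        and $w_\gamma(sz^2)>0$, whence
        \[
            \overline{f}(\overline{x})=\overline{y}^2
        \]
        in $k(\sigma)$. The subfield $k(\overline{x},\overline{y})$ of $k(\sigma)$ is then the
        function field of an elliptic curve, contrary to L\"uroth's theorem.
    \end{proof}
\end{proposition}

The following theorem, with $k=\CC$, shows that $R$-equivalence is not finite over any of the
fields~\eqref{eq:fields}.

\begin{theorem}\label{thm:main}
    Let $k$ be an algebraically closed field of characteristic not $2$, let $f\in k[x]$ be a monic
    separable cubic, and let $K$ be a field such that
    \[
        k(s,t)\subseteq K\subseteq k\Lau{s}\Lau{t}.
    \]
    Then the smooth projective geometrically rational threefold $X=X(f,s,t)$ over $K$ admits a
    surjection
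    \[
        X(K)/R\rightarrow\PP^1(k),
    \]
    whose restriction to one fiber of $X(K)/R\rightarrow\CH_0(X)$ is still surjective. If
    $K=k\Lau{s}\Lau{t}$, then $X$ is moreover unirational over $K$.
    \begin{proof}
        Restrict the standard valuation of $k\Lau{s}\Lau{t}$ to $K$. The value group has basis
        $v(s),v(t)$, and the residue field is $k$. By Proposition~\ref{prop:invariant}, the map
        $\red\circ\,\pi$ is defined on $X(K)/R$. The curve $E$ is defined over $k$, and for
        $P\in E(k)$ we have $\red\pi(\iota P)=x(P)$. Since $x:E(k)\rightarrow\PP^1(k)$ is
        surjective, the classes of the points $\iota P$ already map onto $\PP^1(k)$.

        We show that these points are all rationally equivalent. As $X$ becomes rational over an
        extension of degree $4$, the group $A_0(X)$ is killed by $4$. Base change and push-forward
        along $\iota$ give a homomorphism
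        \[
            \Pic^0(E)(k)\rightarrow A_0(X).
        \]
        Its source is divisible, so it is zero. Hence $[\iota P]=[\iota Q]$ in $\CH_0(X)$ for all
        $P,Q\in E(k)$.

        Finally, let $K=k\Lau{s}\Lau{t}$. After a translation, we may write
        $f=x(x-\lambda_1^2)(x-\lambda_2^2)$ with $\lambda_i\in k^*$. Let $L=K(\sqrt{s},\sqrt{t})$,
        and let $N\in K[\tau]$ be the minimal polynomial of a primitive element of $L/K$. The
        field $K$ is $t$-adically complete. By Krasner's lemma, if $\delta$ is a sufficiently high
        power of $t$, then each of the four monic quartics $N\pm\delta/\lambda_i$ has a root which
        generates $L$. Each of them is therefore a norm from $L(\tau)$. Put $x=\delta^2/N^2$. Then
        \[
            x-\lambda_i^2=-\frac{\lambda_i^2}{N^2}\,(N-\delta/\lambda_i)(N+\delta/\lambda_i),
        \]
        and $-1$ is a square in $k$, so $f(x)$ is the product of a square and a norm from
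        $L(\tau)$. In particular, it is a norm from both $K(\sqrt{s})(\tau)$ and
        $K(\sqrt{t})(\tau)$. The generic fiber of $\pi$, a product of two conics, thus becomes
        isomorphic to $\PP^1\times\PP^1$ over the finite extension $K(\tau)$ of $K(x)$, and $X$ is
        dominated by a $K$-rational threefold.
    \end{proof}
\end{theorem}

\begin{scholium}
    Let $K$ be a field with a valuation whose value group $\Gamma$ satisfies
    $|\Gamma/2\Gamma|\geq 4$, and whose residue field $k$ has characteristic not $2$. Suppose
    either that $k$ is not algebraic over a finite field, or that $k$ is infinite and the valuation
    is henselian. Then there is a smooth projective geometrically rational threefold $X$ over $K$
    such that $X(K)/R$ is infinite.
    \begin{proof}
        Choose $s,t\in K^*$ with values independent in $\Gamma/2\Gamma$. By
        Proposition~\ref{prop:invariant}, it is enough to find a monic integral cubic $f$ with
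        separable reduction such that the points of $E(K)$ have infinitely many reductions.

        In the first case, there is an elliptic curve $y^2=g(x)$ over $k$, with $g$ monic, that has
        a $k$-point $\overline{P}$ of infinite order. In characteristic $0$, take the point
        $(3,5)$ on $y^2=x^3-2$. In characteristic $p$, choose $\theta\in k$ transcendental over
        $\FF_p$, put $D=\theta^3-\theta$, and take the point $(D\theta,D^2)$ on $y^2=x^3-D^2x$.
        Over $k(\sqrt{D})$ this becomes the point $(\theta,\sqrt{D})$ of $y^2=x^3-x$, which is not
        torsion because it is not algebraic over $\FF_p$. Lift the coordinates of $\overline{P}$
        and the coefficients of $g$ to the valuation ring, and adjust the constant term so that the
        lifted point lies on the lifted curve $E$. Reduction is a group homomorphism on $E(K)$, so
        the multiples of this point have distinct reductions.

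        In the remaining case, $k$ is an infinite algebraic extension of a finite field and the
        valuation is henselian. Take $f=x^3-x$. The reduced curve has infinitely many $k$-points by
        Hasse's bound, and they all lift by Hensel's lemma.
    \end{proof}
\end{scholium}

The scholium covers, for instance, all finite extensions of the fields~\eqref{eq:fields}, and the
field $\QQ_p^{\mathrm{nr}}\Lau{t}$ for odd $p$. We turn now to hypersurfaces, where the equivariant
description of $R$-equivalence takes the place of the explicit invariant.

\begin{theorem}\label{thm:fano}
    Let $d\geq 4$ and $d\leq n\leq d+3$, and let $m_3,\ldots,m_n$ be distinct elements of
    \[
        \{t,\ s,\ st,\ st^2,\ \ldots,\ st^{d-1}\}.
    \]
    Let $K$ be a field such that $\CC(s,t)\subseteq K\subseteq\CC\Lau{s}\Lau{t}$. Then the smooth
    Fano hypersurface $X\subset\PP^n_K$ defined by
    \[
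        x_0^d+x_1^d+x_2^d+m_3x_3^d+\cdots+m_nx_n^d=0
    \]
    has uncountably many $R$-equivalence classes in one fiber of $X(K)/R\rightarrow\CH_0(X)$.
    \begin{proof}
        Let $L=K(s^{1/d},t^{1/d})$. It is Galois over $K$ with group $G=\mu_d\times\mu_d$, where
        $(\alpha,\beta)$ multiplies $s^{1/d}$ by $\alpha$ and $t^{1/d}$ by $\beta$. The standard
        valuation of $\CC\Lau{s^{1/d}}\Lau{t^{1/d}}$ shows that $L/K$ is totally ramified over
        $\CC$. Write $m_i=s^{a_i}t^{b_i}$, and define characters of $G$ by
        $\chi_i(\alpha,\beta)=\alpha^{a_i}\beta^{b_i}$. Let $Y\subset\PP^n_{\CC}$ be the Fermat
        hypersurface
        \[
            u_0^d+\cdots+u_n^d=0,
        \]
        and let $G$ act on it by fixing $u_0,u_1,u_2$ and multiplying $u_i$ by $\chi_i$ for
        $i\geq 3$. The substitution $u_i=x_i$ for $i\leq 2$ and $u_i=s^{a_i/d}t^{b_i/d}x_i$ for
        $i\geq 3$ identifies $X$ with the twist of $Y$ by $L/K$. The plane Fermat curve
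        \[
            C=Y\cap\{u_3=\cdots=u_n=0\}
        \]
        has positive genus and is contained in $Y^G$.

        We verify the hypothesis of Corollary~\ref{cor:countable}. Let $\chi$ be a character of $G$,
        and put $H=\ker\chi$. The fixed locus $Y^H$ is the disjoint union of the intersections of
        $Y$ with the projectivized eigenspaces of $H$. The piece which contains $C$ has
        coordinates $u_0,u_1,u_2$ and those $u_i$ for which $\chi_i$ is trivial on $H$, that is,
        for which $\chi_i$ is a power of $\chi$. Each $\chi_i$ has order $d$, and the order of
        $\chi$ divides $d$, so any such $\chi_i$ generates the same group as $\chi$. But the
        elements
        \[
            (0,1),\ (1,0),\ (1,1),\ \ldots,\ (1,d-1)
        \]
        generate distinct subgroups of $(\ZZ/d)^2$. Hence there is at most one such $i$, and the
        component of $Y^H$ containing $C$ is either $C$ itself or a Fermat surface of degree $d$
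        in $\PP^3$. Since $d\geq 4$, this surface has a non-zero holomorphic $2$-form and so is not
        uniruled. It has only countably many rational curves, for otherwise one of the countably
        many components of the scheme of morphisms from $\PP^1$ to the surface would provide a
        covering family.

        By Corollary~\ref{cor:countable}, the subset $C(\CC)$ of $X(K)$ meets uncountably many
        $R$-equivalence classes. The hypersurface $X$ is Fano because $d\leq n$, so it is
        rationally connected~\cite{kollar-book}*{Theorem~V.2.13}, and $A_0(X)$ is killed by a
        positive integer~\cite{ct-cime}*{Proposition~11.1}. The homomorphism to $A_0(X)$ from the
        divisible group $\Pic^0(C)(\CC)$ is therefore zero, and all the points of $C(\CC)$ have the
        same class in $\CH_0(X)$.
    \end{proof}
\end{theorem}

In both theorems, the points in question lie on a complex curve of positive genus. The divisibility
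of its Jacobian makes them rationally equivalent. The role of the second variable is to confine the
reductions of rational curves to fixed loci, in which too few rational curves are available to make
them $R$-equivalent.

\end{document}
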